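\documentclass{amsart}
\usepackage{amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb {R}}
\def\Z{\mathbb {Z}}
\def\cB{\mathcal B}
\def\cU{\mathcal U}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{A smooth flow with exactly one non-periodic orbit.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\begin{abstract}
We construct $C^\infty$ foliations of closed manifolds with exactly one
non-compact leaf, and others with any finite or countable number of them.
This answers a question of S. Hurder.
\end{abstract}

\section{Introduction}

\subsection{Foliations with few non-compact leaves :}
We begin with the question and with what is known about it; a fuller account
is in E. Vogt's paper \cite{V2}. Manifolds and vector fields are of class
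$C^\infty$.

In the familiar foliations of closed manifolds, either all the leaves are
compact or a continuum of them are not. S. Hurder asked whether this is a
general fact (\cite{L}, see also \cite{V2}):

{\bf Question :} {\em Can a foliation of a closed manifold have exactly one
non-compact leaf? Can the set of its non-compact leaves be non-empty and
finite, or countable? Does the answer depend on the class of
differentiability?}

In codimension one the answer is negative, because the union of the
non-compact leaves is open (A. Haefliger \cite{H}). Vogt \cite{V2} proved that
it is also negative in codimension two. He obtained the same conclusion in any
codimension, for oriented foliations admitting a closed form with positive
integral on every compact leaf. To our knowledge the question has remained
open in general, in every class of differentiability. We answer it with
$C^\infty$ flows:

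\begin{theorem}\label{main}
Let $M$ be a closed manifold of dimension $d\ge 3734$ with a free action of
the circle, and let $\mathfrak n\in\{1,2,\dots\}\cup\{\aleph_0\}$. There is a
nowhere vanishing $C^\infty$ vector field on $M$, equal to the generator of
the action outside a flow box, which has exactly $\mathfrak n$ non-periodic
orbits.
\end{theorem}

For instance, every sphere of large odd dimension has a smooth foliation by
circles and one line.

Here is the example for $\mathfrak n=1$. We remove from a flow box a
contractible compact set $K$, and we deviate the flow so that only one orbit
runs into $K$. Then we fill in $K$ with circles, in three steps. At each step
a diffeomorphism of the complement twists the orbits until they converge to
the central circles of a nilmanifold.

The scheme has two points in common with G. Carron's counterexample to Bueler's conjecture
\cite{C}. On an infinite cyclic cover, he first lets the geometry fix a bound
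$M_p$ on the $p^{\rm th}$ piece, and only then prescribes on this piece a
quantity of size $(M_p+1)2^p$. We choose the strength of the twisting in a similar
way (Lemma \ref{diag}), and this is what makes the flow smooth along $K$. Our
set $K$ is also built on an infinite periodic chain. The twisting itself
extends Thurston's version of Sullivan's counterexample to the periodic orbit
conjecture \cite{S}. We also use the mirror symmetry of Wilson's plug \cite{W}
and approximation by conjugation in the spirit of \cite{AK}. An infinite chain
of pieces foliated by circles already appears in Vogt's foliation of $\R^3$
\cite{V1}.

\section{A technical point : filling in a closed set with circles :}

We give the functions and the vector fields on a manifold $N$ the {\em fine
topology}. A basic neighborhood of $0$ is defined by conditions
\begin{equation}\label{fine}
\|T\|_{C^{k_j}(L_j)}<\eta_j ,
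\end{equation}
where $(L_j)$ is a locally finite family of compact sets, and the integers
$k_j$ and the numbers $\eta_j>0$ are arbitrary. Sums, products, derivatives
along a vector field and push-forward by a fixed diffeomorphism are
continuous.

\begin{lemma}\label{diag}
Let $\cU$ be a fine neighborhood of $0$ on $N$.
\begin{enumerate}
\item If $(\varphi_p)_{p\ge1}$ are functions with compact support, there are
numbers $a_p>0$ such that $\sum\varphi_p/a_p\in\cU$.
\item If $S\subset N$ is closed, every vector field on $N\setminus S$ which is
small enough in the fine topology of $N\setminus S$ extends by zero to a
smooth element of $\cU$.
\end{enumerate}
\end{lemma}
{\it Proof.--} We may assume that $\cU$ is given by (\ref{fine}). For $T$ with
compact support, the number
$$|T|_p=\|T\|_{C^p(N)}+\sup_j\eta_j^{-1}\|T\|_{C^{k_j}(L_j)}$$
is finite. If $|T_p|_p<2^{-p}$ for all $p\ge1$, then $\sum T_p$ converges in
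every $C^k$ norm and belongs to $\cU$. For (1), take $M_p=|\varphi_p|_p$ and
$a_p=(M_p+1)2^p$. For (2), take a locally finite partition of unity
$(\varphi_p)$ on $N\setminus S$ with compact supports. The conditions
$|\varphi_pT|_p<2^{-p}$ hold on a fine neighborhood of $0$ in $N\setminus S$.
{\hfill $\Box$}

\medskip
We now fix $M$ and $\mathfrak n$ as in Theorem \ref{main}, and denote by $V_0$
the generator of the action, normalized to have period $4$. We choose an open
tube $(\R/4\Z)\times\R^{d-1}\subset M$ in which $V_0=\partial_t$, and we let
$\cB=\{|t|<1\}$. Let $N$ be an open subset of $M$ containing $M\setminus\cB$.
A vector field on $N$ is {\em good} if it does not vanish, equals $V_0$
outside $\cB$ and has exactly $\mathfrak n$ non-periodic orbits. It is {\em
approximable} if it does not vanish and each of its fine neighborhoods
contains a good field. It suffices to find an approximable field on $M$.

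Consider the Heisenberg group $\R^\ell\times\R^\ell\times\R$, with the law
$$({\bf a},{\bf b},c)({\bf a}',{\bf b}',c')
=({\bf a}+{\bf a}',{\bf b}+{\bf b}',c+c'-{\bf a}\cdot{\bf b}').$$
For a map $F=({\bf a},{\bf b},c)$ to this group we have
\begin{equation}\label{MC}
F^{-1}dF=(d{\bf a},\,d{\bf b},\,dc+{\bf a}\cdot d{\bf b}).
\end{equation}
Let $Z(\ell)$ be the quotient on the left by the subgroup of integer points.
It is a closed connected manifold on which the group acts on the right. The
left invariant fields $X=(X_1,\dots,X_\ell)$, $Y=(Y_1,\dots,Y_\ell)$, $R$,
equal to the coordinate fields at the identity, give a frame on $Z(\ell)$. All
the orbits of the central field $R$ are periodic.

In a product $Q\times Z(\ell)$, we call {\em fibres} the sets
$\{b\}\times Z(\ell)$. A function is {\em basic} if it depends only on $b$. A
vector field is basic if it has the form $(W(b),0)$. Since the fibres are
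connected, these properties can be checked locally.

Suppose that we are given the following data.
\begin{itemize}
\item[(a)] An open set $O\subset N\cap\cB$, identified with a product
$Q\times Z(\ell)$.
\item[(b)] A smooth function $\chi:N\to[0,1]$, basic on $O$, whose support in
$N$ is contained in $O$. We denote by $\Omega$ the interior of $\{\chi=1\}$.
\item[(c)] A union of fibres $S\subset\Omega$, closed in $N$ and possibly
empty.
\item[(d)] An approximable field $W$ on $N\setminus S$, basic on
$O\setminus S$, and a basic map $\gamma:O\to\R^{\ell-1}$ such that $W\gamma$
does not vanish on $O\setminus S$.
\end{itemize}
On $O\setminus S$ we put
$$e=\frac{W\gamma}{|W\gamma|^2},\qquad
f=\chi\,(e,-e\cdot\gamma),\qquad g=\chi\,(\gamma,1).$$
The maps $f$ and $g$ are basic, take their values in $\R^\ell$ and satisfy
\begin{equation}\label{fg}
f\cdot g=0,\qquad f\cdot Wg=\chi^2 .
\end{equation}
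For a function $\beta$ on $N\setminus S$, we define
\begin{equation}\label{Phi}
\Phi(\beta)=\beta^2W+(\beta\,Wf-f\,W\beta)\cdot X
+(\beta\,Wg-g\,W\beta)\cdot Y+\chi^2R ,
\end{equation}
the last three terms being extended by zero outside $O$. At a point where
$\chi=1$ we have $d\chi=0$, hence $\Phi(1-\chi)=R$. Consequently
$\Phi(1-\chi)$ extends to a smooth field $W'$ on $N$, equal to $R$ on $\Omega$
and to $W$ outside the support of $\chi$.

\begin{proposition}\label{fill}
The field $W'$ is approximable on $N$.
\end{proposition}
{\it Proof.--} On $O\setminus S$ the component of $W'$ along $Q$ is
$(1-\chi)^2W$ and its component along $R$ is $\chi^2$. So $W'$ does not
vanish.

Let $\cU$ be a fine neighborhood of $0$ on $N$. By Lemma \ref{diag}(2), there
is a fine neighborhood $\cU'$ of $0$ on $N\setminus S$ such that the sum of
any two of its elements extends by zero to an element of $\cU$. Choose a
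locally finite partition of unity $(\varphi_p)$ on $O\setminus S$, made of
basic functions with compact support. The family $(\chi\varphi_p)$ is locally
finite in $N\setminus S$. Since $\Phi$ is continuous, Lemma \ref{diag}(1)
gives numbers $a_p>0$ such that
$$\beta=1-\chi+\sum_p\frac{\chi\varphi_p}{a_p}
\qquad\text{satisfies}\qquad \Phi(\beta)-\Phi(1-\chi)\in\cU'.$$
The function $\beta$ is positive on $N\setminus S$, basic on $O\setminus S$
and equal to $1$ outside the support of $\chi$.

We put $F=(f/\beta,g/\beta,0)$ and define a diffeomorphism $h$ of
$N\setminus S$ by
$$h(b,z)=(b,z\,F(b))\quad\text{on }O\setminus S,\qquad
h={\rm Id}\quad\text{elsewhere.}$$
As $W$ is basic, (\ref{MC}) and (\ref{fg}) give
$$h_*W=W+W(f/\beta)\cdot X+W(g/\beta)\cdot Y+\frac{\chi^2}{\beta^2}\,R,$$
that is $\beta^2h_*W=\Phi(\beta)$.

Now that $\beta$ and $h$ are fixed, we choose a good field $W''$ on
$N\setminus S$ so close to $W$ that $\beta^2h_*(W''-W)\in\cU'$. This field
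need not be basic. On $N\setminus S$ we have
$$\beta^2h_*W''-W'=\bigl(\Phi(\beta)-\Phi(1-\chi)\bigr)+\beta^2h_*(W''-W).$$
Hence $\beta^2h_*W''$ extends to a smooth field $\widetilde W\in W'+\cU$ on
$N$, equal to $R$ at the points of $S$. The set $S$ is a union of periodic
orbits of $\widetilde W$, and the other orbits are the images under $h$ of
those of $W''$. Moreover $\widetilde W=W''=V_0$ outside $\cB$. Therefore
$\widetilde W$ is good. {\hfill $\Box$}

\section{Construction of the example and further comments}

\subsection{The obstacle}
For $i=0,1,2,3$, let $Z_i=Z(\ell_i)$ and $E_i=\R^{4\ell_i+4}$, where
$$(\ell_0,\ell_1,\ell_2,\ell_3)=(2,14,74,374).$$
The spaces $E_i$ have dimensions $12,60,300,1500$, so that
\begin{equation}\label{dim}
\ell_i-1=1+\sum_{j<i}\dim E_j .
\end{equation}
We write the coordinates of $\cB$ as
$$(t,a,w,\xi)\in(-1,1)\times\R\times E_0\times P,\qquad
\xi=(u,v,x,y)\in P=E_1\times E_2\times E_3\times\R^m,$$
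with $m=d-1874\ge1860=\dim(E_1\times E_2\times E_3)$. We choose a compact set
$A\subset\R$ of cardinality $\mathfrak n$ and a smooth proper function
$\psi\ge0$ on $\R$ with zero set $A$. We put
$$q=t^2+\psi(a)+|w|^2 .$$

The manifold $Z_i$ is parallelizable of dimension $2\ell_i+1$, so it embeds
with trivial normal bundle in the unit sphere of $E_i$. For $i\ge1$, let $T_i$
be the open cone over a tubular neighborhood of $Z_i$ in this sphere. It is a
product with fibre $Z_i$. The norm is basic, and the sets $\lambda Z_i$ with
$\lambda>0$ are fibres. For $i=0$ we take instead an open subset $T_0$ of the
unit ball of $E_0$, containing $0$, which is a product with fibre $Z_0$. We
fix a point $p_i\in Z_i$ for $i\ge1$. We also fix a smooth function
$\rho:E_3\to[0,1/4]$ with zero set $Z_3$, basic on $T_3$ and equal to $1/4$
outside a compact subset of $T_3$.

Let $\lambda:\R\to[0,3]$ be continuous and $4$-periodic, vanishing exactly on
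$4\Z$, with $\lambda=3$ on $[1/2,5/2]$ and $\lambda\le1$ on $[3,4]$. For
$i=1,2$ we define a periodic chain of cones and arcs by
$$U^i_\sigma=\lambda(\sigma)Z_i\ \text{ if }\sigma\in[0,3]+4\Z,\qquad
U^i_\sigma=\{\lambda(\sigma)p_i\}\ \text{ otherwise.}$$
The set $\{(\sigma,u):u\in U^i_\sigma\}$ is closed.

Let $\Lambda\subset E_3$ be the union of the segments joining $p_3$ to the
points of $Z_3$. A point of $\Lambda\setminus Z_3$ is written in a unique way
as $x=(1-s)z+sp_3$, with $z\in Z_3\setminus\{p_3\}$ and $0<s<1$. We put
$\sigma(x)=\log\frac{s}{1-s}$. Finally, we let $\Sigma\subset P$ be the
compact set made of the points $(0,0,x,0)$ with $x\in Z_3$, and of the points
$(u,v,x,0)$ with
$$x\in\Lambda\setminus Z_3,\qquad u\in\rho(x)U^1_{\sigma(x)},\qquad
v\in\rho(x)U^2_{\sigma(x)+2}.$$

\begin{lemma}\label{shrink}
The set $\Sigma$ is contractible. There is a point $o\in\Sigma$ such that, in
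any open neighborhood $D$ of $\Sigma$, an isotopy with compact support in $D$
carries $\Sigma$ into an arbitrarily small ball around $o$.
\end{lemma}
{\it Proof.--} For $0\le\tau\le3$, we slide each chain to the left by
$$(\sigma,\lambda(\sigma)z)\mapsto(\sigma-\tau,\lambda(\sigma-\tau)z'),$$
where $z'=z$ if $[\sigma-\tau,\sigma]$ does not meet $4\Z$, and $z'=p_i$
otherwise. This is a continuous deformation of the chain, because $\lambda$
vanishes on $4\Z$. For $\tau=3$ we always have $z'=p_i$.

We apply it to $u/\rho$ and $v/\rho$, while $x$ moves on its segment so that
$\sigma(x)$ decreases by $\tau$. Since $ds/d\sigma=s(1-s)$, the displacement
of $x$ is at most a constant times $s(1-s)|z-p_3|$. It tends to $0$ as $x$
approaches $Z_3$, because
$$1-|x|^2=s(1-s)|z-p_3|^2 .$$
As $|u|,|v|\le3\rho$, the deformation extends by the identity over $Z_3$. It
ends in the subset
$$u=\rho\,\lambda(\sigma)p_1,\qquad v=\rho\,\lambda(\sigma+2)p_2$$
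of $\Sigma$, which is a continuous graph over the star-shaped set $\Lambda$.
So $\Sigma$ is contractible, say to the point $o=(o',0)$.

We regard $\Sigma$ as a subset of $E=E_1\times E_2\times E_3$, and $E$ as a
subspace of $\R^m$. By extending and smoothing the contraction, we get smooth
maps $G_s:E\to E$ with $G_0={\rm Id}$ and $G_1=o'$, such that $G_s(\Sigma)$
stays as close to $\Sigma$ as we wish. We follow the three isotopies of
embeddings $E\to E\times\R^m$
$$\zeta\mapsto(\zeta,s\epsilon\zeta),\qquad
\zeta\mapsto(G_s(\zeta),\epsilon\zeta),\qquad
\zeta\mapsto(o',\epsilon_s\zeta),$$
where $\epsilon_s$ decreases from $\epsilon$ to an arbitrarily small positive
number. For small $\epsilon$, the image of $\Sigma$ stays in $D$. We extend
the velocity field along the track of $\Sigma$ to a time dependent field with
compact support in $D$, and we integrate it. {\hfill $\Box$}

\medskip
The obstacle is the set $K=\{q=0\}\times\Sigma\subset\cB$. We filter it by the
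closed sets
$$K_1=K,\qquad K_2=K\cap\{|v|=3\rho\},\qquad K_3=K\cap\{\rho=0\},\qquad
K_4=\emptyset,$$
and we put $S_i=K_i\setminus K_{i+1}$. Consider the open subsets of $\cB$
$$O_1=\{u\in T_1,\ |u|>2\rho>0\},\quad
O_2=\{v\in T_2,\ |v|>2\rho>0\},\quad O_3=\{x\in T_3\}.$$
The set $O_i$ is a product with fibre $Z_i$; we speak of $i$-fibres and of
$i$-basic objects. The set $U^i_\sigma$ is a fibre whenever
$\lambda(\sigma)>1$. Hence
\begin{equation}\label{sat}
K_j\cap O_i\text{ is a union of $i$-fibres for }j\ge i .
\end{equation}
Moreover, for every $\sigma$, one of the numbers $\lambda(\sigma)$,
$\lambda(\sigma+2)$ equals $3$. Hence $u\in3\rho Z_1$ on $S_1$, and
$v\in3\rho Z_2$ on $S_2$.

Let $\theta:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$, with compact
support in $(-2,2)$. Let $\kappa_i:E_i\to[0,1]$ be smooth and basic, with
compact support in $T_i$. We require that $\kappa_0=1$ near $0$ and
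$\kappa_3=1$ near $Z_3$. For $i=1,2$, we require that $\kappa_i=1$ near $3Z_i$
and that its support lies in $\{2<|\cdot|<4\}$. We define
\begin{align*}
\chi_1&=\kappa_1(u/\rho)\,\theta(|v|/4\rho)\,
\theta\bigl((q+|y|^2)/\rho^2\bigr)\,\theta(|x|/2),\\
\chi_2&=\kappa_2(v/\rho)\,\theta(|u|/4\rho)\,
\theta\bigl((q+|y|^2)/\rho^2\bigr)\,\theta(|x|/2),\\
\chi_3&=\kappa_3(x)\,\theta\bigl(4(q+|u|^2+|v|^2+|y|^2)\bigr).
\end{align*}
When $\rho\to0$, the supports of $\chi_1$ and $\chi_2$ accumulate only on
$K_3$. So these two functions extend by zero to smooth functions on
$M\setminus K_3$, with supports in $O_1$ and $O_2$. The function $\chi_3$ is
smooth on $M$, with support in $O_3$. If $\Omega_i$ denotes the interior of
$\{\chi_i=1\}$, then
\begin{equation}\label{chi}
S_i\subset\Omega_i,\qquad\text{and $\chi_i$ is $j$-basic on $O_j$ for }j\ge i ,
\end{equation}
the second assertion being understood where $\chi_i$ is defined.

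\begin{lemma}\label{cutoff}
Every neighborhood of $\Sigma$ in $P$ contains the support of a smooth
function $\nu:P\to[0,1]$, with compact support and equal to $1$ near $\Sigma$,
such that:
\begin{enumerate}
\item $\nu$ is $1$-basic on $O_1$ and $2$-basic on $O_2$;
\item for all small enough $r>0$, $\nu$ is $3$-basic near each point of
$O_3\cap\{q\le4r\}$ which is not in $\Omega_1\cup\Omega_2$.
\end{enumerate}
\end{lemma}
{\it Proof.--} We take $\nu=1-(1-\nu')(1-\nu'')$. The first function is
$$\nu'=\theta(\rho/\delta)\,\theta\bigl(|(u,v,y)|/5\delta\bigr).$$
It is $i$-basic on $O_i$ for $i=1,2,3$ and equals $1$ near
$\Sigma\cap\{\rho<\delta\}$. Its support lies in the given neighborhood if
$\delta$ is small.

The second one is $\nu''=\alpha_1(x,u/\rho)\,\alpha_2(x,v/\rho)\,\alpha_3(y)$.
Here $\alpha_3$ is a cut-off function equal to $1$ near $0$, with small
support. The function $\alpha_1$ is a cut-off function equal to $1$ near the
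compact set
$$\{(x,\bar u):x\in\Lambda,\ \rho(x)\ge\delta,\ \bar u\in U^1_{\sigma(x)}\},$$
with support very close to it. The part of this set where $|\bar u|>1$ is a
union of fibres. So we can replace $\alpha_1$ by its average over the fibres
for $|\bar u|\ge2$, and interpolate by a function of $|\bar u|$ for
$3/2\le|\bar u|\le2$, without losing these properties. We choose $\alpha_2$ in
the same way, with $U^2_{\sigma(x)+2}$. Then (1) holds.

The function $\nu''$ equals $1$ near $\Sigma\cap\{\rho\ge\delta\}$, and its
support is as close to this set as we wish. The compact set
$K\cap\{\rho\ge\delta\}$ lies in $\Omega_1\cup\Omega_2$. We can therefore
arrange that $\{q\le4r\}\times\supp\nu''\subset\Omega_1\cup\Omega_2$ for small
$r$. This gives (2), because $\nu=\nu'$ outside $\supp\nu''$. {\hfill $\Box$}

\subsection{A good field outside the obstacle}
We construct by induction, for $k\ge1$, functions $\nu_k$ as in Lemma
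\ref{cutoff}, compact neighborhoods $D_k$ of $\Sigma$ contained in the
interior of $\{\nu_k=1\}$, and diffeomorphisms $\phi_k$ of $P$. We write
$\Theta_k=\phi_k\circ\dots\circ\phi_1$ and $\Theta_0={\rm Id}$.

Suppose that $\nu_k$, $D_k$ and $\Theta_{k-1}$ are chosen. By Lemma
\ref{shrink}, there is $\phi_k$, the end of an isotopy with compact support in
the interior of $D_k$, such that $\Theta_k^{-1}(\Sigma)$ has diameter less
than $2^{-k}$. We then choose $\nu_{k+1}$ with support contained in $D_k$ and
within distance $2^{-k}$ of $\Sigma$, so that
$\Theta_k^{-1}(\supp\nu_{k+1})$ still has diameter less than $2^{-k}$.

The compact sets $\Theta_{k-1}^{-1}(D_k)=\Theta_k^{-1}(D_k)$ decrease, and
their diameters tend to $0$. Hence
\begin{equation}\label{point}
\bigcap_k D_k=\Sigma,\qquad
\bigcap_k\Theta_{k-1}^{-1}(D_k)=\{\xi_*\}
\end{equation}
for a single point $\xi_*\in P$.

Choose $r_k\in(0,1/4)$, with $r_{k+1}<r_k/2$, such that Lemma \ref{cutoff}(2)
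holds for $\nu_k$ and $r_k$. Let $\Xi_k(t,\xi)$ be a time dependent vector
field on $P$, odd in $t$, with compact support in
$\{r_k/2<|t|<r_k\}\times D_k$, whose flow from $t=-r_k$ to $t=-r_k/2$ is
$\phi_k$. Let $\kappa_0'$ be a basic function on $T_0$ with $\kappa_0'(0)=1$,
with compact support in the interior of $\{\kappa_0=1\}$. We define
$$V=\partial_t+\sum_k\kappa_0'(w/r_k)\,\theta\bigl(2\psi(a)/r_k\bigr)\,
\Xi_k(t,\xi)$$
on $\cB\setminus K$, and $V=V_0$ outside $\cB$. The supports of the terms of
the sum accumulate only on $K$, so $V$ is smooth on $M\setminus K$.

\begin{lemma}\label{good}
The field $V$ is good on $M\setminus K$.
\end{lemma}
{\it Proof.--} Along an orbit in $\cB$ we have $\dot t=1$, and $a,w$ are
constant. The reflection $t\mapsto-t$ changes $V$ into $-V$. An orbit starting
from $(-1,a,w,\xi)$ exists for $-1\le t<0$. If it reaches $t=0$ in
$M\setminus K$, then by symmetry it reaches $(1,a,w,\xi)$, and it is periodic.
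If not, then together with its mirror image and the arc of orbit outside $\cB$
it forms one non-periodic orbit. Every orbit that meets $\cB$ is of one of
these two kinds, and the other orbits are periodic.

If $a\notin A$ or $w\ne0$, only finitely many terms of the sum act, and the
orbit reaches $t=0$ outside $K$. Suppose that $a\in A$ and $w=0$. At time
$-r_k$ the $P$-coordinate is $\Theta_{k-1}(\xi)$. If this point is outside
$D_k$ for some $k$, it never moves again, and the orbit reaches $t=0$ outside
$K$. Otherwise the $P$-coordinate stays in $D_k$ for $-r_k\le t<0$, for every
$k$, and the orbit tends to $K$. By (\ref{point}), this happens only for
$\xi=\xi_*$. So there is exactly one non-periodic orbit for each $a\in A$.
{\hfill $\Box$}

\subsection{Justification}
We apply Proposition \ref{fill} four times. The first application removes
nothing and adds nothing; its purpose is to replace $V$ by a more symmetric
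field. The three others fill in $S_1$, $S_2$ and $S_3$.

{\it Step 0.} We take $N=M\setminus K$, $S=\emptyset$, $W=V$, $\gamma=t$ and
$$O_0=\bigcup_k\{r_k/2<|t|<r_k,\ w\in r_kT_0\}.$$
This disjoint union is a product with fibre $Z_0$, by means of the coordinate
$w/r_k$, and $V$ is basic on it. Let $\tau_k:\R\to[0,1]$ be smooth, with
compact support in $\{r_k/2<|t|<r_k\}$, and equal to $1$ near the support in
time of $\Xi_k$. We take for $\chi$ the function
$$\chi_0=\sum_k\tau_k(t)\,\kappa_0(w/r_k)\,\theta\bigl(\psi(a)/r_k\bigr)\,
\nu_k(\xi).$$
Its support in $M\setminus K$ is contained in $O_0$, and its $k^{\rm th}$ term
is supported in $\{q\le4r_k\}$. Conditions (a)--(d) hold, and we get an
approximable field $W_0$ on $M\setminus K$.

We have $Vt=1$, and $V=\partial_t$ on $\{\chi_0<1\}\cap\cB$. On $\{\chi_0=1\}$
the field $W_0$ is the central field of $Z_0$. So in $\cB$ the field $W_0$ is
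given by (\ref{Phi}) with $\partial_t$ in place of $V$. In particular it has
components only along $(t,w)$, and it depends on $\xi$ only through $\chi_0$
and $\partial_t\chi_0$. By Lemma \ref{cutoff}:
\begin{itemize}
\item[($\ast$)] $W_0$ is $1$-basic on $O_1\setminus K$ and $2$-basic on
$O_2\setminus K$. It is $3$-basic near each point of $O_3\setminus K$ which is
not in $\Omega_1\cup\Omega_2$.
\end{itemize}

{\it Steps 1, 2, 3.} At step $i$ we take
$$N=M\setminus K_{i+1},\quad O=O_i\setminus K_{i+1},\quad S=S_i,\quad
\chi=\chi_i,\quad W=W_{i-1},$$
and we call $W_i$ the resulting field. For $\gamma$ we take successively
$$(t,w),\qquad(t,w,u),\qquad(t,w,u,v),$$
which have the right number of components by (\ref{dim}).

Conditions (a), (b) and (c) follow from (\ref{sat}) and (\ref{chi}). Formula
(\ref{Phi}) adds components only along $E_i$. Hence, in $\cB$, the field
$W_{i-1}$ has components only along the coordinates which form $\gamma$, and
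$W_{i-1}\gamma$ does not vanish. It remains to check that $W_{i-1}$ is
$i$-basic on $O_i\setminus K_i$.

For this we use two remarks, where $1\le i<j\le3$. First, on $\Omega_i$ the
field $W_i$ is the central field of $Z_i$, which is $j$-basic. Second, if
$W_{i-1}$ is $j$-basic near a point of $O_j\setminus K_i$, then so is $W_i$.
Indeed $\chi_i$, the map $\gamma$ of step $i$ and the frame of $Z_i$ are all
$j$-basic.

For $i=1$, the required property is part of ($\ast$).

For $i=2$, consider a point of $O_2\setminus K_2$. If it lies in
$S_1\subset\Omega_1$, the first remark applies. Otherwise it is not in $K$,
and we use ($\ast$) and the second remark.

For $i=3$, consider a point of $O_3\setminus K_3$. If it lies in $\Omega_2$,
the first remark applies to $W_2$. If it lies in $\Omega_1\setminus\Omega_2$,
it is not in $K_2$; the first remark applies to $W_1$, and then the second one
to $W_2$. Otherwise it is not in $K$, and we use ($\ast$) and twice the second
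remark.

Thus $W_3$ is an approximable field on $M\setminus K_4=M$. In particular $M$
carries a good field, and Theorem \ref{main} is proved. {\hfill $\Box$}

\subsection{Further comments}
Taking the product with a closed connected manifold, we obtain $C^\infty$
foliations of closed manifolds with exactly $\mathfrak n$ non-compact leaves,
for every dimension $p\ge1$ of the leaves and every codimension at least
$3733$. So the answer to the first two parts of Hurder's question is positive
in every class $C^r$ with $0\le r\le\infty$.

We have not tried to lower the codimension. By \cite{H} and \cite{V2} it must
be at least $3$, and we do not know the optimal value. The cut-off functions
are essential to the construction, which says nothing about real analytic
foliations. Nor do we control the dimension of the closure of the exceptional
leaf, which is the subject of Question 1.3 of \cite{V2}.

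\end{document}
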